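\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,tikz-cd}
\setlist[enumerate]{label=(\arabic*),font=\upshape}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\bK}{\mathbf K}
\newcommand{\bB}{\mathbf B}
\newcommand{\bI}{\mathbf I}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\oR}{\overline R}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\hocolim}{hocolim}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Definition}{Definition}[section]
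\newtheorem{Remark}{Remark}[section]
\newenvironment{Proof}{\par\noindent\textbf{Proof:} }{\qed\medskip}

\title{Representation Theory of Free Groups and the\\ Algebraic $K$-Theory of Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

It is an old ambition to describe the higher algebraic $K$-theory of a field in terms of classical algebra. Matsumoto's presentation of $K_2$ and the Bloch--Suslin description of $K_3$ are the first instances, and the theory of mixed Tate motives predicts that all the groups are controlled by one Hopf algebra. Carlsson \cite{rep} proposed that the right classical object is a representation ring, related to $K$-theory by derived completion. Carlsson and Joshua \cite{cj} pursue this for the absolute Galois group of a field with an algebraically closed subfield. Their statements concern $\ell$-adic completions, which do not see the uniquely divisible part of $K$-theory. For an algebraically closed field, that part is everything in degrees $\geq2$ except the torsion.

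We show that representation rings account for the \emph{integral} $K$-theory of \emph{every} field, once the Galois group is exchanged for a suitable diagram of groups. Over an algebraically closed field the groups can be taken to be free. The outcome is a chain complex, made of tuples of matrices, whose homology contains the Hopf algebra of mixed Tate motives in all weights.

Let $k$ be algebraically closed. For $q\geq0$, let $R_q$ be the abelian group generated by the tuples $(A_0,\dots,A_q)$ of invertible matrices over $k$ of a common size, subject to two relations:
\[
(A_i)_i=(gA_ih)_i\quad\text{for invertible $g,h$},\qquad
\begin{pmatrix}A'_i&*\\0&A''_i\end{pmatrix}_{\!i}=(A'_i)_i+(A''_i)_i .
\]
Since $A_0$ can be normalized to the identity, $R_q$ is the representation ring of the free group $\Gamma_q$ on $q$ generators. Omitting and repeating entries makes $R_\bullet$ a simplicial $\lambda$-ring. Let $H_q(k)$ be the homology of the complex
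\[
\cdots\longrightarrow R(\Gamma_3)\longrightarrow R(\Gamma_2)\longrightarrow R(\Gamma_1)\longrightarrow R(\Gamma_0),
\qquad
\partial(A_0,\dots,A_q)=\sum_i(-1)^i(A_0,\dots,\widehat{A_i},\dots,A_q).
\]
A bar over a representation ring denotes the kernel of the dimension map. Thus $\oR_q^{\otimes s}$ is a summand of the representation ring of $\Gamma_q\times\dots\times\Gamma_q$.

For any field $F$, let $\cA=\bigoplus_{n\geq0}R\Gamma(F,\Q(n))$ be the graded algebra of rational motivic cochains. Let $\cB_n(F)$ be the weight $n$ part of the bar construction $\Q\otimes_{\cA}\Q$. Following Bloch and K\v{r}\'{\i}\v{z} \cite{bk}, the \emph{Hopf algebra of mixed Tate motives} is $\bigoplus_nH^0(\cB_n(F))$.

\begin{Theorem}\label{first}
Let $k$ be an algebraically closed field of any characteristic.
\begin{enumerate}
\item There is a natural spectral sequence
\[
E^1_{s,j}=H_j(\oR_\bullet^{\otimes s})\Longrightarrow K_j(k),
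\]
with $s\geq0$ and $E^1_{s,j}=0$ for $j<s$.
\item $H_1(k)\cong k^*$, $H_2(k)=0$, and $H_q(k)$ is a rational vector space for $q\geq3$.
\item For $q\geq1$ there is a natural isomorphism
\[
H_q(k)\otimes\Q\cong\bigoplus_{n\geq1}H^{2n-1-q}(\cB_n(k)),
\]
and the Adams operation $\psi^m$ of $R_\bullet$ acts on the $n$-th summand by $m^n$. In particular, for $n\geq2$ the weight $n$ part of the Hopf algebra of mixed Tate motives is the $2^n$-eigenspace of $\psi^2$ on $H_{2n-1}(k)$.
\end{enumerate}
\end{Theorem}

\begin{Remark}
For $k=\overline\Q$, Borel's computation \cite{borel} shows that each $\cB_n$ is concentrated in degree zero. So $H_{2n}(\overline\Q)=0$ for $n\geq1$, and $H_{2n-1}(\overline\Q)$ is the space of framed mixed Tate motives of weight $n$ for $n\geq2$. By \cite{krs2}, such motives are generated by multiple polylogarithms at algebraic arguments. For $k=\overline{\mathbb F}_p$ the complex is exact in all degrees $\geq2$.
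\end{Remark}

Theorem \ref{first} comes from a statement about spectra that holds over any field $F$. Let $\bK=\bK(F)$ be the connective $K$-theory spectrum, and write $\Z$ also for the Eilenberg--MacLane spectrum. Let $\cJ$ be the $2$-category of finite products of block triangular subgroups of general linear groups over $F$. Its $1$-morphisms are homomorphisms, and its $2$-morphisms are conjugations by $F$-points. A field is \emph{large} if it is existentially closed in $F((t))$ \cite{pop}. Examples are algebraically closed fields, $\mathbb R$, $\Q_p$ and fields of Laurent series.

\begin{Theorem}\label{second}
Let $F$ be any field.
\begin{enumerate}
\item There is an equivalence of $E_\infty$-algebras over $\Z$
\[
\hocolim_{H\in\cJ^{op}}R(H)\ \simeq\ \Z\wedge_{\bK}\Z .
\]
\item The spectrum $\bK$ is the inverse limit of a tower whose $s$-th layer is the $s$-fold tensor power of the chain complex $\bQ=\Sigma^{-1}\hocolim_H\oR(H)$.
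\item For each $n$ there is an equivalence
\[
\hocolim_{H\in\cJ^{op}}CH^n(BH)\otimes\Q\ \simeq\ \cB_n(F)[2n].
\]
\item If $F$ is large, then $\bQ$ is equivalent to the complex $\oR^{sp}_\bullet$ of totally split representations of free groups (Definition \ref{split}). If $F$ is algebraically closed, this complex is $\oR_\bullet$.
\end{enumerate}
\end{Theorem}

The ring $R(H)$ is the coordinate ring of the space of semisimple conjugacy classes in $H$. So part (1) says that a point of the derived Tate motivic Galois group $\operatorname{Spec}(\Z\wedge_\bK\Z)$ is a homotopy coherent choice of one conjugacy class in every $H$. It also shows that $\Z\wedge_\bK\Z$, which is defined only as an $E_\infty$-ring, comes from a simplicial $\lambda$-ring.

Two things are not achieved here. First, the input to these constructions is linear algebra over $F$, so they are not the model built from the Galois group alone that is sought in \cite{rep,cj}. Second, we do not prove that $\cB_n(F)$ is concentrated in degree zero, which is the content of the Beilinson--Soul\'e and $K(\pi,1)$ conjectures. For algebraically closed $k$, Theorem \ref{first} makes those conjectures equivalent to a statement about characters of free groups: $H_{2n}(k)=0$, and $\psi^2=2^n$ on $H_{2n-1}(k)\otimes\Q$, for all $n\geq1$.

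\section{Motivation/Discussion}

\subsection{Generalities on derived completion}

The derived completion of a commutative ring spectrum $A$ along a map $A\to B$ is the total spectrum of the cosimplicial spectrum with terms $B\wedge_A\dots\wedge_AB$ \cite{completion}. In \cite{rep,cj}, $A$ is built from Galois representations and its completion is compared with $K$-theory. We take $A=\bK$ and $B=\Z$. Completion then changes nothing, and the representation rings turn up in the individual terms. No result of \cite{cj} is used below.

The closest precedent is a theorem of Lawson \cite{lawson}: smashing the deformation $K$-theory of a group with $\Z$ over $ku$ gives its deformation representation ring. Lemma \ref{decat} is an elementary discrete analogue, and the idea of using it comes from there. Our other ingredient is the principle that $K$-theory is left Kan extended from objects that classify vector bundles. For smooth algebras this was observed by Bhatt and Lurie; see \cite[Appendix A]{ehksy}.

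\subsection{The special case of mixed Tate motives}

Bloch and K\v{r}\'{\i}\v{z} obtain their Hopf algebra from algebraic cycles. Iwanari \cite{iwanari} identifies the whole bar construction with a derived motivic Galois group, and Morava \cite{morava} studies Koszul duals of $K$-theory spectra from the same point of view.

There has long been a wish for a description by linear algebra. Beilinson, Goncharov, Schechtman and Varchenko \cite{bgsv} proposed pairs of simplices. Kupers, Rudenko and Sierra \cite{krs1} proposed a Lie coalgebra built from the homology of general linear groups. They proved that it is the motivic one for number fields \cite{krs2}, and they conjecture this for all fields. The complex $R_\bullet$ is much larger than these candidates, but its comparison with motives is unconditional in every weight. Its differential is modelled on the configuration complexes of Suslin \cite{suslin}.

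\subsection{Groupoids versus isomorphism classes}

The argument has two steps. Think of $(A_0,\dots,A_q)$ as a list of isomorphisms between two vector spaces. Such lists form a contractible simplicial set. If we keep track of automorphisms, then letting $q$ vary leaves only a pair of vector spaces of equal dimension, and the $K$-theory of such pairs is $\bK\times_\Z\bK$.

Now discard the automorphisms, by passing from the $K$-theory spectrum of each $\Gamma_q$ to its representation ring. By Schur's lemma, this is the operation $-\wedge_\bK\Z$. Hence $|R_\bullet|$ is the fiber product of two copies of $\Z$ over $\Z\wedge_\bK\Z$.

\section{Algebraic $K$-Theory of Representations}

We work in $\infty$-categories, so all colimits and smash products are derived. Chain complexes are identified with $\Z$-module spectra, and $[m]$ raises homological degree by $m$. A spectrum is \emph{$m$-connective} if its homotopy vanishes below degree $m$. For an exact category $\cC$, let $S_n\cC$ be the groupoid of objects with an admissible filtration of length $n$.

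\begin{Proposition}\label{standard}
The following facts are standard.
\begin{enumerate}
\item \textbf{Delooping:} $\Omega^\infty\Sigma\,\bK(\cC)\simeq|S_\bullet\cC|$ \cite{waldhausen}.
\item \textbf{Products:} If $\cC$ is $F$-linear, then $\bK(\cC)$ is a $\bK$-module. If it also has a biexact $F$-bilinear symmetric monoidal structure, then $\bK(\cC)$ is an $E_\infty$-algebra over $\bK$. Both structures are functorial, natural isomorphisms included \cite{barwick,em}.
\item \textbf{D\'evissage:} Let $\cC$ be $F$-linear and abelian. Suppose that its objects have finite length and its simple objects have endomorphism ring $F$. Then $\bK(\cC)$ is the free $\bK$-module on the isomorphism classes of simple objects \cite[\S5]{quillen}.
\item \textbf{Cofinality:} Let $\cC'\subseteq\cC$ be full and closed under extensions, and suppose that every object of $\cC$ is a summand of an object of $\cC'$. Then $K_j(\cC')\to K_j(\cC)$ is injective for $j=0$ and bijective for $j>0$ \cite[IV.8.9, V.2.3]{weibel}.
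\item \textbf{Sifted colimits:} A category with finite coproducts is sifted. Sifted colimits commute with smash products, with $\Omega^\infty$ on connective spectra, and with forgetting an $E_\infty$-structure \cite[1.4.3.9, 3.2.3.2]{lurie}.
\item \textbf{Rigidity:} Let $F$ be algebraically closed. If $\ell\neq\operatorname{char}F$, then $\pi_*\bK^\wedge_\ell=\Z_\ell[\beta]$ with $\beta$ of degree $2$. If $\ell=\operatorname{char}F$, then $\pi_*\bK^\wedge_\ell=\Z_\ell$ \cite[IV.5, VI.1]{weibel}.
\end{enumerate}
\end{Proposition}

\begin{Lemma}\label{decat}
For $\cC$ as in item (3), the truncation map $\bK(\cC)\wedge_\bK\Z\to K_0(\cC)$ is an equivalence.
\end{Lemma}
\begin{Proof}
By item (3), the source is a wedge of copies of $\Z$ indexed by the simple objects. So it is discrete, and its $\pi_0$ is $K_0(\cC)$.
\end{Proof}

The truncation map is natural in $\cC$, and multiplicative when $\cC$ has a tensor product. The same is therefore true of this equivalence, although the basis used in its proof is not natural.

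We write $\bB=\Z\wedge_\bK\Z$, and make it a $\Z$-algebra through the right-hand factor.

\section{Colimits over Linear Groups}

\begin{Definition}
For $d=(d_1,\dots,d_n)\in\N^n$, let $P_d$ be the $F$-group of invertible block upper triangular matrices with diagonal blocks of sizes $d_1,\dots,d_n$. The objects of $\cJ$ are the finite products of such groups. The groupoid $\Map(H,H')$ has the homomorphisms of algebraic groups $H\to H'$ as objects. A morphism from $\phi$ to $\phi'$ is an element $h\in H'(F)$ with $\phi'=h\phi h^{-1}$.
\end{Definition}

The product of groups is a product in $\cJ$, and the trivial group is a terminal object. Let $\Rep H$ be the category of finite dimensional algebraic representations of $H$ over $F$, and let $R(H)$ be its Grothendieck ring. Both are contravariant functors on $\cJ$.

\begin{Lemma}\label{representable}
There are equivalences, natural in $H\in\cJ$,
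\[
S_n\Rep H\simeq\coprod_{d\in\N^n}\Map(H,P_d),\qquad \bK(\Rep H)\wedge_\bK\Z\simeq R(H).
\]
\end{Lemma}
\begin{Proof}
A homomorphism $H\to P_d$ is a filtered representation with an adapted basis, and $P_d(F)$ acts simply transitively on adapted bases. This gives the first equivalence.

The unipotent radical of $H$ acts trivially on a simple representation. The quotient by it is a product of general linear groups, whose simple representations have endomorphism ring $F$ \cite[II.2.8]{jantzen}. So Lemma \ref{decat} gives the second equivalence.
\end{Proof}

Let $T$ be a small groupoid. Write $X_T(H)$ for the groupoid of functors from $T$ to the one-object groupoid $BH(F)$. Let $\cJ_T$ be the category of pairs $(H,\xi)$ with $\xi\in X_T(H)$. For a functor $M$ from $\cJ^{op}$ to spaces or spectra, put
\[
L(T,M)=\colim_{(H,\xi)\in\cJ_T^{op}}M(H).
\]
This is the coend of $X_T$ with $M$. It is contravariant in $T$, and it preserves colimits in each of $X_T$ and $M$. In particular,
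\begin{equation}\label{coyoneda}
L(T,\Map(-,P))\simeq X_T(P),\qquad L(T,R)\simeq L(T,\bK\Rep)\wedge_\bK\Z ,
\end{equation}
by the co-Yoneda lemma and Lemma \ref{representable} respectively. The functor $X_T$ preserves finite products, so $\cJ_T$ has finite products and $\cJ_T^{op}$ is sifted. Note that $\cJ_\emptyset=\cJ$.

For nonempty $T$, let $\cC_T$ be the exact category of functors from $T$ to finite dimensional $F$-vector spaces whose values all have the same dimension. Each pair $(H,\xi)$ gives an exact tensor functor $\xi^*:\Rep H\to\cC_T$.

\begin{Proposition}\label{kan}
The dimension maps induce an equivalence $L(\emptyset,\bK\Rep)\to\Z$. For nonempty $T$, the functors $\xi^*$ induce an equivalence $L(T,\bK\Rep)\to\bK(\cC_T)$. Both are maps of $E_\infty$-algebras over $\bK$.
\end{Proposition}
\begin{Proof}
The last assertion holds because the colimits are sifted. All the spectra are connective, so we may test the equivalences after applying $\Omega^\infty\Sigma$. By items (1) and (5) of Proposition \ref{standard}, the source becomes the realization of the simplicial space
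\[
[n]\longmapsto L(T,S_n\Rep)\simeq\coprod_{d\in\N^n}X_T(P_d).
\]
Here we have used Lemma \ref{representable} and (\ref{coyoneda}).

Suppose that $T$ is nonempty. The graded pieces of a filtered object of $\cC_T$ have constant dimensions. Choosing an adapted basis at each object of $T$ therefore identifies the right side with $S_n\cC_T$, and this identification is the map induced by the functors $\xi^*$.

If $T$ is empty, each $X_T(P_d)$ is a point. The simplicial space is then the nerve of the monoid $\N$, whose realization is a circle. So $L(\emptyset,\bK\Rep)$ has only one nonzero homotopy group, $\pi_0\cong\Z$. The dimension map is surjective on $\pi_0$, hence an equivalence.
\end{Proof}

\begin{Corollary}\label{colimit}
The dimension maps induce an equivalence $\colim_{\cJ^{op}}R\simeq\bB$ of $E_\infty$-algebras over $\Z$.
\end{Corollary}
\begin{Proof}
Apply $-\wedge_\bK\Z$ to the first equivalence of Proposition \ref{kan}.
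\end{Proof}

The Adams operations are natural endomorphisms of $R$, so they now act on $\bB$. Let $D$ be the discrete groupoid with two objects $a$ and $b$.

\begin{Corollary}\label{square}
The square
\[
\begin{tikzcd}
L(D,M)\arrow[r]\arrow[d]&L(\{a\},M)\arrow[d]\\
L(\{b\},M)\arrow[r]&L(\emptyset,M)
\end{tikzcd}
\]
is cartesian for $M=\bK\Rep$ and for $M=R$.
\end{Corollary}
\begin{Proof}
For $M=\bK\Rep$ the corners are $\bK(\cC_D)$, $\bK$, $\bK$ and $\Z$. The category $\cC_D$ of pairs of vector spaces of equal dimension is cofinal in the category of all pairs. So $K_j(\cC_D)\cong K_j(F)\oplus K_j(F)$ for $j>0$, and all four maps are isomorphisms on $\pi_0=\Z$. Hence the square is cartesian. The case $M=R$ follows from (\ref{coyoneda}).
\end{Proof}

\section{Derived Completions}

Let $\bI$ be the fiber of $\bK\to\Z$. From now on we define $\bQ$ to be $\bI\wedge_\bK\Z$. This agrees with Theorem \ref{second}. Indeed, the cofiber sequence $\bQ\to\Z\to\bB$ and Corollary \ref{colimit} give
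\begin{equation}\label{Q}
\Sigma\bQ\simeq\bB/\Z\simeq\colim_{\cJ^{op}}\oR,
\end{equation}
because $R=\Z\oplus\oR$ and $\cJ$ is weakly contractible. Write $\bI^s$ for the $s$-fold smash power of $\bI$ over $\bK$.

\begin{Proposition}\label{tower}
The spectrum $\bK$ is the inverse limit of the tower $\{\bK/\bI^{s+1}\}_s$. The fiber of $\bK/\bI^{s+1}\to\bK/\bI^s$ is the tensor power $\bQ^{\otimes s}$ over $\Z$, and it is $s$-connective.
\end{Proposition}
\begin{Proof}
Since $\bI$ is $1$-connective, $\bI^s$ is $s$-connective. This gives the first claim. The fiber in question is the cofiber of $\bI^{s+1}\to\bI^s$, which is $\bI^s\wedge_\bK\Z$. This equals $\bQ^{\otimes s}$, because base change is symmetric monoidal.
\end{Proof}

By \cite[Proposition 2.14]{mnn}, this is the tower of partial totalizations defining the derived completion of $\bK$ along $\bK\to\Z$. Next we compute the first few homotopy groups of $\bQ$. Let $K_3^{ind}(F)$ be the quotient of $K_3(F)$ by the products.

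\begin{Proposition}\label{low}
We have $\pi_1\bQ\cong F^*$ and $\pi_2\bQ=0$, and there is an exact sequence
\[
\Tor(F^*,F^*)\to K_3^{ind}(F)\to\pi_3\bQ\to F^*\otimes F^*\to K_2(F)\to0 .
\]
\end{Proposition}
\begin{Proof}
Use the cofiber sequence $\bI^2\to\bI\to\bQ$. The spectrum $\bI^2$ is $2$-connective, with $\pi_2=F^*\otimes F^*$. This group maps to $K_2(F)$ by the product, which is surjective by Matsumoto's theorem. The K\"unneth spectral sequence gives an exact sequence
\[
(K_1\otimes K_2)\oplus(K_2\otimes K_1)\to\pi_3\bI^2\to\Tor(F^*,F^*)\to0 .
\]
The left-hand term maps onto the products in $K_3(F)$. The long exact homotopy sequence now gives all three claims.
\end{Proof}

This is a form of the Bloch--Wigner sequence, with $\pi_3\bQ$ in place of the pre-Bloch group.

\begin{Proposition}\label{divisible}
If $F$ is algebraically closed, then $\pi_j\bQ$ is uniquely divisible for $j\geq2$.
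\end{Proposition}
\begin{Proof}
Fix a prime $\ell$. We have $\bB/\ell\simeq\mathbb F_\ell\wedge_{\bK^\wedge_\ell}\Z_\ell$. If $\ell$ is the characteristic, rigidity shows that this is $\mathbb F_\ell$. Otherwise $\Z_\ell$ is the cofiber of $\beta$ on $\bK^\wedge_\ell$, so $\bB/\ell$ has homotopy only in degrees $0$ and $3$.

In both cases $\pi_j(\bB/\ell)=0$ for $j\geq4$. Hence $\ell$ acts bijectively on $\pi_j\bB=\pi_{j-1}\bQ$ for $j\geq4$. The remaining group $\pi_2\bQ$ is zero.
\end{Proof}

\section{$K$-Theory of Free Groups}

Let $T_q$ be the groupoid with objects $a,b$ freely generated by arrows $x_0,\dots,x_q$ from $a$ to $b$. These form a cosimplicial groupoid under $D$. Each $T_q$ is connected, with fundamental group $\Gamma_q$. An object of $\cC_{T_q}$ is a pair of vector spaces with isomorphisms $A_0,\dots,A_q$ from the first to the second. Thus $\cC_{T_q}$ is equivalent to the category of finite dimensional representations of $\Gamma_q$.

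\begin{Definition}\label{split}
An object $(A_0,\dots,A_q)$ of $\cC_{T_q}$ is \emph{totally split} if every composition factor of every nonempty subtuple has endomorphism ring $F$. Let $\cC^{sp}_q$ be the full subcategory of such objects, and let $R^{sp}_q$ be its Grothendieck group.
\end{Definition}

The subcategory $\cC^{sp}_q$ is closed under subobjects, quotients and extensions. It is also preserved by omitting or repeating entries. If $F$ is algebraically closed, every object is totally split.

\begin{Lemma}\label{eigen}
Let $F$ be large, and let $A_1,\dots,A_m\in GL_N(F)$. There is a matrix $C\in GL_N(F)$ such that each $A_i^{-1}C$ has $N$ distinct eigenvalues in $F$.
\end{Lemma}
\begin{Proof}
Large fields are infinite. So we may choose $g\in GL_N(F)$ such that all leading principal minors of all the matrices $A_i^{-1}g$ are nonzero. Over $F((t))$, put $C=g\cdot\operatorname{diag}(t,t^2,\dots,t^N)$.

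The sum of the principal $j\times j$ minors of $A_i^{-1}C$ has valuation exactly $1+2+\dots+j$. The Newton polygon of the characteristic polynomial therefore has $N$ sides of distinct slopes, and the polynomial has $N$ distinct roots in $F((t))$.

The existence of $C$ and of these roots amounts to solving a finite system of equations and inequations with coefficients in $F$. Since $F$ is existentially closed in $F((t))$, the system has a solution in $F$.
\end{Proof}

\begin{Lemma}\label{contractible}
Let $F$ be large. The simplicial set $Y_\bullet(d)\subseteq P_d(F)^{\bullet+1}$ of totally split tuples is contractible.
\end{Lemma}
\begin{Proof}
It contains every vertex, so it is nonempty. Let $Z$ be a finite simplicial subset. By Lemma \ref{eigen}, there is a block diagonal $C\in P_d(F)$ such that, for every vertex $A$ of $Z$, each diagonal block of $A^{-1}C$ has distinct eigenvalues in $F$.

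Append any number of copies of $C$ to a simplex of $Z$. We claim that the result is totally split. A subtuple with no appended entry is a face of the given simplex. A subtuple with only appended entries is a trivial representation. Any other subtuple contains both $C$ and a vertex $A$ of $Z$. Each of its composition factors $S$ occurs in one of the diagonal blocks, so $A^{-1}C$ acts on $S$ with distinct eigenvalues in $F$. The division algebra $\operatorname{End}(S)$ preserves an eigenline, and hence equals $F$.

So the inclusion of $Z$ extends over the cone on $Z$, and is null-homotopic. Since $Z$ was arbitrary, $Y_\bullet(d)$ is contractible.
\end{Proof}

\begin{Proposition}\label{free}
If $F$ is large, there is an equivalence of chain complexes $\oR^{sp}_\bullet\simeq\bQ$.
\end{Proposition}
\begin{Proof}
Forgetting the isomorphisms $A_i$ gives a map of $\bK$-modules $|\bK(\cC^{sp}_\bullet)|\to\bK(\cC_D)$. We first show that it is an equivalence. Choosing adapted bases gives
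\[
S_n\cC^{sp}_q\simeq\coprod_{d\in\N^n}Y_q(d)\big/\!\!\big/\big(P_d(F)\times P_d(F)\big),
\]
where the two factors act by left and right multiplication. By Lemma \ref{contractible}, the realization in $q$ is $\coprod_dBP_d(F)\times BP_d(F)$, which is $S_n\cC_D$. Realizing in $n$ proves the claim.

By Corollary \ref{square}, the fiber of the first projection $\bK(\cC_D)\to\bK$ is $\bI$. Now apply $-\wedge_\bK\Z$, and use Lemma \ref{decat} for each $\cC^{sp}_q$. The projection becomes the dimension map $|R^{sp}_\bullet|\to\Z$, and its fiber becomes $\bQ$.
\end{Proof}

\begin{Proposition}\label{equivariant}
Let $F=k$ be algebraically closed. For $q\geq1$ there is an isomorphism $\pi_{q+1}\bB\cong H_q(k)$ that commutes with the Adams operations.
\end{Proposition}
\begin{Proof}
By Proposition \ref{kan}, (\ref{coyoneda}) and Lemma \ref{decat}, the restriction maps $\xi^*:R(H)\to R_q$ induce an equivalence $L(T_q,R)\simeq R_q$. It is natural in $q$, and it commutes with Adams operations because each $\xi^*$ does.

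For every $H$, the map $|X_{T_\bullet}(H)|\to X_D(H)$ is an equivalence, since its fiber is the contractible space $|H(k)^{\bullet+1}|$. Hence $|R_\bullet|\simeq L(D,R)$, again compatibly with Adams operations.

The square of Corollary \ref{square} is natural in $M$. For $M=R$, its other three corners are $\Z$, $\Z$ and $\bB$. Its Mayer--Vietoris boundary map is the required isomorphism.
\end{Proof}

\section{Weights}

In this section $R(H)$ and $CH^*(BH)$ are tensored with $\Q$, and all colimits are over $\cJ^{op}$. We use two standard facts about rational motivic cohomology.

First, write $\cA_n(X)=R\Gamma(X,\Q(n))$ for a smooth $F$-scheme $X$. The Chern character is a natural equivalence of $E_\infty$-algebras $\bK(X)_\Q\simeq\bigoplus_n\cA_n(X)[2n]$ \cite[14.2.17]{cd}. For a nonnegatively graded $\cA$-module $M$, write $\|M\|=\bigoplus_nM_n[2n]$. Then $\bK_\Q\simeq\|\cA\|$, and
\[
\|M\|\wedge_\bK\Z\simeq\|M\otimes_\cA\Q\|,\qquad\text{so}\qquad \bB_\Q\simeq\bigoplus_n\cB_n(F)[2n].
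\]
Let $p_n$ be the projection of $\bB_\Q$ onto its $n$-th summand.

Second, let $\cA_n(BH)$ be the limit of $\cA_n(X)$ over smooth affine $F$-schemes $X$ equipped with an $H$-torsor. This is a functor of $H\in\cJ$, and it is computed by the usual finite dimensional approximations to $BH$ \cite{totaro}, \cite[\S12]{kr}. By homotopy invariance and the projective bundle formula, $\cA(BH)$ is a free $\cA$-module on the monomials in the Chern classes of the diagonal blocks of $H$. Consequently the weight $n$ part of $\cA(BH)\otimes_\cA\Q$, shifted by $[2n]$, is the vector space $CH^n(BH)$.

\begin{Proposition}\label{adams}
There is a map $\beta_n:\colim CH^n(BH)\to\cB_n(F)[2n]$ such that $p_n\simeq\beta_n\circ\colim\ch_n$. The operation $\psi^m$ acts on the summand $\pi_*(\cB_n(F)[2n])$ of $\pi_*\bB_\Q$ by $m^n$.
\end{Proposition}
\begin{Proof}
Let $\cA(BH)_{\leq n}$ be the quotient of $\cA(BH)$ by the weights above $n$. A representation of $H$ gives a vector bundle on the base of each $H$-torsor. The Chern character and the projection to weight zero therefore give maps of $\bK$-modules
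\[
\bK(\Rep H)\longrightarrow\|\cA(BH)_{\leq n}\|\longrightarrow\Q .
\]
They are natural in $H$, and their composite is the dimension map.

Apply $-\wedge_\bK\Z$ and project to weight $n$. The truncation does not affect this weight, so we obtain natural maps
\[
R(H)\xrightarrow{\ \ch_n\ }CH^n(BH)\longrightarrow\cB_n(F)[2n].
\]
Their composite is the map $R(H)\to\bB_\Q$ of Corollary \ref{colimit}, followed by $p_n$. Passing to the colimit gives $\beta_n$.

Since $\ch_n\circ\psi^m=m^n\ch_n$, we have $p_n\psi^m=m^np_n$ on homotopy groups, for every $n$. This proves the second claim.
\end{Proof}

To show that $\beta_n$ is an equivalence, we need to know that completing each $R(H)$ does not change the colimit. The next lemma adapts an argument of Quillen for simplicial rings \cite{quillen2}. Let $J\subseteq R(H)$ be the augmentation ideal.

\begin{Lemma}\label{connective}
For each $r\geq1$, the complex $\colim J^r$ is $r$-connective.
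\end{Lemma}
\begin{Proof}
Put $V=J/J^2$. We have $\pi_0\bB_\Q=\Q$, so $\pi_0\colim J=0$ and hence $\pi_0\colim V=0$. As the colimit is sifted, $\colim V^{\otimes m}$ is $m$-connective for every $m$.

The ring $R(H)$ is a localization of a polynomial ring, so $J$ is a regular maximal ideal. The usual computation with the Koszul complex gives a natural isomorphism
\[
\Tor_j^{R(H)}(J^r,\Q)\cong\ker\big(\Sym^rV\otimes\Lambda^jV\to\Sym^{r+1}V\otimes\Lambda^{j-1}V\big),
\]
induced by $J^r\to J^r/J^{r+1}=\Sym^rV$. In characteristic zero, the right side is a natural direct summand of $V^{\otimes(r+j)}$. Its colimit is therefore $r$-connective for every $j$. Filtering by the Postnikov tower, we find that
\[
\colim\big(J^r\otimes^L_{R(H)}\Q\big)\simeq(\colim J^r)\otimes_{\bB_\Q}\Q
\]
is $r$-connective. The displayed equivalence uses siftedness again.

Finally, $\colim J^r$ is a connective module over the connective ring $\bB_\Q$, and $\pi_0\bB_\Q=\Q$. Tensoring such a module with $\Q$ over $\bB_\Q$ preserves its lowest nonzero homotopy group. The lemma follows.
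\end{Proof}

\begin{Proposition}\label{chow}
The map $\beta_n$ is an equivalence.
\end{Proposition}
\begin{Proof}
Both $R(H)$ and $CH^*(BH)$ are rings of symmetric functions, in variables $e^{\pm x_i}$ and $x_i$ respectively. So the Chern character gives a natural isomorphism
\[
R(H)/J^r\cong CH^*(BH)/(CH^{>0}(BH))^r .
\]
The right side is graded. The operation $\psi^2$ acts on its degree $n$ part by $2^n$, and that part is $CH^n(BH)$ when $r>n$.

Fix $j$, and take $r>\max(j,n)$. By Lemma \ref{connective}, the map $\pi_j\bB_\Q\to\pi_j\colim R(H)/J^r$ is an isomorphism. Hence $\colim\ch_n$ maps the $2^n$-eigenspace of $\psi^2$ on $\pi_j\bB_\Q$ isomorphically onto $\pi_j\colim CH^n(BH)$. By Proposition \ref{adams}, $p_n$ maps the same eigenspace isomorphically onto $\pi_j(\cB_n(F)[2n])$. So $\beta_n$ is an isomorphism on $\pi_j$.
\end{Proof}

\section{Proof of the Main Theorems}

\noindent\textbf{Proof of Theorem \ref{second}:}
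Part (1) is Corollary \ref{colimit}. Part (2) is Proposition \ref{tower} together with (\ref{Q}). Part (3) is Proposition \ref{chow}, and part (4) is Proposition \ref{free}. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{first}:}
By Proposition \ref{free} we have $\bQ\simeq\oR_\bullet$. Each $\oR_q$ is free abelian, so the Eilenberg--Zilber theorem gives $\bQ^{\otimes s}\simeq\oR_\bullet^{\otimes s}$. The homotopy spectral sequence of the tower in Proposition \ref{tower} is the one in part (1). It converges because $\bI^s$ is $s$-connective.

For $q\geq1$ we have $H_q(k)=H_q(\oR_\bullet)=\pi_q\bQ$. So part (2) follows from Propositions \ref{low} and \ref{divisible}.

Finally, $\pi_{q+1}(\cB_n[2n])=H^{2n-1-q}(\cB_n)$. So part (3) follows from Propositions \ref{equivariant} and \ref{adams}. \qed

\medskip
We close with two consequences for arbitrary fields.

\begin{Corollary}
For every field $F$, the $E_\infty$-ring $\Z\wedge_{\bK(F)}\Z$ underlies a simplicial $\lambda$-ring. In particular, it has Adams operations that are ring endomorphisms, with no integer inverted. For every $E_\infty$-algebra $A$ over $\Z$, the spaces of algebra maps satisfy
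\[
\Map(\Z\wedge_{\bK(F)}\Z,\,A)\simeq\lim_{H\in\cJ}\Map(R(H),A).
\]
\end{Corollary}
\begin{Proof}
The functor $R$ takes values in $\lambda$-rings. The forgetful functor from simplicial $\lambda$-rings to $E_\infty$-algebras over $\Z$ preserves sifted colimits, since on both sides these are computed on underlying chain complexes. Both claims now follow from Theorem \ref{second}(1).
\end{Proof}

\begin{Corollary}
Let $F$ be any field, with algebraic closure $k$ and absolute Galois group $G$. Let $G$ act on the complexes $\oR_\bullet^{\otimes s}$ for $k$ through its action on matrix entries. There is a spectral sequence
\[
E^1_{s,j}=H_j\big((\oR_\bullet^{\otimes s}\otimes\Q)^G\big)\Longrightarrow K_j(F)\otimes\Q .
\]
\end{Corollary}
\begin{Proof}
The spectral sequence of Theorem \ref{first}(1) is $G$-equivariant by naturality. Every tuple of matrices, and every class in $K_j(k)$, is defined over a finite extension of $F$. So $G$ acts on all the groups involved with open stabilizers. Taking invariants is exact on rational representations of this kind. A transfer argument gives $(K_j(k)\otimes\Q)^G=K_j(F)\otimes\Q$.
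\end{Proof}

\end{document}
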